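# The range of the signature map: a Paley–Wiener theorem for rough paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which tensor series over $\mathbb R^d$ are signatures of paths, a problem posed by Hambly and Lyons. A series is the signature of a path of bounded variation if and only if it is group-like and its $n$-th level is bounded by $C^n/n!$. For $p>1$ the analogous converse to Lyons' factorial estimate is false. It becomes true when the estimate is imposed on iterated integrals over an explicit family of order polytopes that includes the simplices. The same quantities give an exact formula for the least $p$-variation of a path with given signature. As an application, we characterise the expected signatures of laws on bounded sets of rough paths.

## 1. Introduction

The universal approximation theorem of Cuchiero, Primavera and Svaluto-Ferro [CPS] says that linear functionals of the signature play the role of polynomials on compact, $p$-variation bounded sets of time-extended càdlàg rough paths. Two basic questions lie behind such theorems. On which set of tensor series are these polynomials evaluated? Which linear functionals on them are expectations over paths? The first was posed by Hambly and Lyons [HL, §1]:

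> Identify those elements of the tensor algebra that are signatures of paths and relate properties of the paths (for example their smoothness) to the behaviour of the coefficients in the signature.

We solve this problem for weakly geometric $p$-rough paths in $\mathbb R^d$, for every $p\ge1$. We answer the second question for laws on sets bounded in $p$-variation.

### 1.1 Previous results

* **Necessary conditions.** Signatures are group-like [Ch, R]. Level $n$ of the signature of a $p$-rough path is bounded by $C^n/(n!)^{1/p}$ [L].
* **Truncations.** By Chow's theorem, every truncation of a group-like series is the truncated signature of a piecewise linear path [FV, Theorem 7.28]. Le Donne and Züst [LZ] showed that a series is the signature of a rectifiable path exactly when the Carnot–Carathéodory norms of its truncations are bounded. Medwed, Paycha and Schmeding [MPS] give an inverse limit description for $p$-variation. Carnot–Carathéodory norms are themselves infima over paths, so this approach does not give a condition on the coefficients.
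* **Series already known to be signatures.** The signature determines the path up to tree-like equivalence [HL, BGLY], and the reduced path can be reconstructed [LX, Ge]. Medwed [M] recently proved the length conjecture of Chang, Lyons and Ni: for a path of bounded variation with signature $(g_n)$, the quantity $(n!\|g_n\|)^{1/n}$ tends to the length of the reduced path.
* **Moments.** Chevyrev and Lyons [CL] proved uniqueness theorems for expected signatures. Zhao [Z, Theorem 19.3] showed that a normalised shuffle-positive series with positive radius of convergence is the mean of a law on group-like series. That law need not come from paths.

To my knowledge, no characterisation of signatures by bounds on their coefficients was known, even for $p=1$.

### 1.2 Notation

Fix $d\ge1$ and $p\ge1$. We use words $w$ in the letters $1,\dots,d$, with length $|w|$, and formal series $x=\sum x_w w$. A polynomial is a finite series. Juxtaposition denotes concatenation, $\sqcup\!\sqcup$ is the shuffle product, and $\langle x,a\rangle=\sum x_wa_w$.

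A real series $x$ is *group-like* if $x_\emptyset=1$ and $\langle x,a\sqcup\!\sqcup b\rangle=\langle x,a\rangle\langle x,b\rangle$ for all polynomials $a,b$. These series form a group $G$ with unit $\mathbf 1$. The inverse is $(x^{-1})_w=(-1)^{|w|}x_{\overleftarrow w}$, where $\overleftarrow w$ is the reversed word. We give $G$ the topology of coefficientwise convergence.

Put $\beta_w=(|w|!)^{-1/p}$ and
$$\rho_M(x)=\max_{1\le|w|\le M}\big(|x_w|/\beta_w\big)^{1/|w|},\qquad \rho(x)=\sup_M\rho_M(x).$$
The binomial theorem gives
$$\sum_{w=uv}\beta_u\beta_v\,r^{|u|}s^{|v|}\le\beta_w(r+s)^{|w|}\qquad(r,s\ge0).\tag{1}$$
Hence $\rho_M$ and $\rho$ are subadditive on $G$. They are also invariant under inversion. The balls $B_L=\{x\in G:\rho(x)\le L\}$ are compact.

A *$p$-rough path* is a continuous map $X:[0,1]\to G$ with $X_0=\mathbf1$ and
$$V_p(X)=\sup_{0=t_0<\dots<t_k=1}\Big(\sum_j\rho(X_{t_{j-1},t_j})^p\Big)^{1/p}<\infty,\qquad X_{s,t}=X_s^{-1}X_t .$$
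Its *signature* is $X_1$.

This is the usual notion of a weakly geometric $p$-rough path, identified with its full lift. Indeed, consider a continuous path of finite $p$-variation in the free step-$\lfloor p\rfloor$ group, with $p$-variation control $\omega$. By Lyons' extension theorem ([L]; [FV, Theorem 9.5]) it has a unique lift of finite $p$-variation to each higher step, and the full lift satisfies $\rho(X_{s,t})\le C_{p,d}\,\omega(s,t)^{1/p}$. So $V_p$ is equivalent to the usual homogeneous $p$-variation norm. After a reparametrisation,
$$\rho(X_{s,t})\le H(t-s)^{1/p}\quad\text{for } s\le t,\qquad\text{with } H\le C_{p,d}V_p(X).\tag{2}$$
For $p=1$, $V_1(X)$ is the length of the underlying path in the $\ell^\infty$ norm.

The Marcus signature of a càdlàg $p$-rough path is by construction the signature of a continuous one [FS]. Our description of the range therefore also covers càdlàg paths.

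### 1.3 Results

A *layered polynomial* with $k$ layers is an expression
$$P=b_1b_2\cdots b_k,\qquad b_j=w_{j1}\sqcup\!\sqcup\cdots\sqcup\!\sqcup w_{jm_j},$$
where $m_j\ge1$ and the $w_{jl}$ are nonempty words. Let $n_j$ be the degree of $b_j$, let $|P|=n=\sum n_j$, and put
$$\operatorname{vol}(P)=\frac{n_1!\cdots n_k!}{n!\,\prod_{j,l}|w_{jl}|!}.$$
Then $P$ is a sum of $n!\operatorname{vol}(P)$ words, counted with multiplicity.

For a smooth path, $\langle X_1,P\rangle$ is an iterated integral over a polytope in $[0,1]^n$. In this polytope the times within each word increase, and each layer precedes the next. Its volume is $\operatorname{vol}(P)$. For a single word it is the simplex, of volume $1/n!$.

For $g\in G$ define
$$q_P(g)=\left(\frac{|\langle g,P\rangle|}{\operatorname{vol}(P)^{1/p}}\right)^{1/|P|},\qquad N_p(g)=\sup_Pq_P(g),$$
$$\Lambda_p(g)=\sup_k\ \limsup_{n\to\infty}\ \max\{q_P(g):|P|=n,\ P\text{ has at most }k\text{ layers}\}.$$

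**Theorem 1.** *For $p\ge1$ and $g\in G$, the following are equivalent.*

1. *$g$ is the signature of a $p$-rough path.*
2. *There is $C$ such that $|\langle g,P\rangle|\le C^{|P|}\operatorname{vol}(P)^{1/p}$ for every layered polynomial $P$.*
3. *$\Lambda_p(g)<\infty$.*

*In that case*
$$\min\{V_p(X):X_1=g\}=\Lambda_p(g)\le N_p(g)\le C_{p,d}\,\Lambda_p(g),$$
*and the minimum is attained by a path with $\rho(X_{s,t})\le\Lambda_p(g)(t-s)^{1/p}$.*

By [BGLY], the minimum is the $p$-variation of the reduced path. So the formula extends length recovery to every $p$. For $p=1$ the criterion simplifies.

**Theorem 2.** *A real series $g$ is the signature of a path of $\ell^\infty$-length at most $L$ if and only if it is group-like and $|g_w|\le L^{|w|}/|w|!$ for every nonempty word $w$.*

Combined with [M], this gives the same statement for any norm on $\mathbb R^d$ and any reasonable tensor norms, with the condition $\|g_n\|\le L^n/n!$.

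The decay rate in Theorem 2 cannot be relaxed.

**Theorem 3.** *Let $d\ge2$ and $0<c_n\to\infty$. There is $g\in G$ with $|g_w|\le c_{|w|}^{|w|}/|w|!$ for all nonempty $w$ which is not the signature of a $p$-rough path for any $p$.*

In particular, Lyons' estimate alone is insufficient for every $p>1$.

Finally, we obtain a path-space version of Hausdorff's moment theorem.

**Theorem 4.** *Let $\Phi$ be a real series with $\Phi_\emptyset=1$. There is a random $p$-rough path $X$ with $V_p(X)$ essentially bounded and $\mathbb E X_1=\Phi$ if and only if, for some $C$,*
$$\langle\Phi,a\sqcup\!\sqcup a\rangle\ge0,\qquad \langle\Phi,P\sqcup\!\sqcup P\rangle\le C^{2|P|}\operatorname{vol}(P)^{2/p}$$
*for all real polynomials $a$ and all layered $P$. For $p=1$ the second condition may be replaced by $|\Phi_w|\le C^{|w|}/|w|!$.*

### 1.4 Method

The main task is to produce a path from a series, in which there is no time parameter. There are three steps.

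1. A Bernstein-type inequality for unitary developments shows that $g$ defines distributions on powers of a compact group (§3). Points of their supports are candidates for lists of successive increments of the path.
2. The bounds on layered polynomials force these lists to have $p$-variation at most $\Lambda_p(g)$ (§4).
3. An integration by parts identity shows that the last increment in such a list can be split at any prescribed size. Repeated splitting gives fine chains from $\mathbf 1$ to $g$, and a limit of these chains is the path (§5).

Unitary developments were introduced into this subject in [CL]. Locating a given path by iterated integrals of localised forms is an idea of Le Jan and Qian [LQ], developed in [Ge]. Detecting supports from the growth of moments is also a key step in [M], where the measures come from a given rectifiable path. The necessity proof in §2 uses Gubinelli's controlled paths [Gu]; a related estimate for rooted trees is due to Boedihardjo [B].

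## 2. The estimate for rough paths

**Lemma 5.** *There is $\kappa=\kappa(p,d)$ with the following property. Let $Y$ be a rough path with $\rho(Y_{s,t})\le\eta(t-s)^{1/p}$. Let $Q$ be built from words $w_1,\dots,w_m$, possibly empty and each used once, by taking shuffle products and appending letters on the right. If $Q$ has degree $n$, then*
$$|\langle Y_1,Q\rangle|\le(\kappa\eta)^n\prod_l\beta_{w_l}.$$

*Proof.* By dilation assume $\eta=1$. Put $N=\lfloor p\rfloor$. Let $\partial_v$ be the linear map that deletes the suffix $v$ from a word and kills words not ending in $v$. For a polynomial $a$ put
$$T^j_{s,t}(a)=\sum_{|v|=j}\langle Y_s,\partial_va\rangle\langle Y_{s,t},v\rangle,\qquad R^m_{s,t}(a)=\sum_{j\ge m}T^j_{s,t}(a).$$
Thus $R^0_{s,t}(a)=\langle Y_t,a\rangle$. The seminorms
$$[a]_m=\sup_{s<t}\frac{|R^m_{s,t}(a)|}{(t-s)^{m/p}},\qquad \|a\|=\max_{|v|+m\le N}[\partial_va]_m$$
are finite, and $\|\emptyset\|=1$. We claim that, for some $C=C(p,d)\ge1$,
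$$\|w\|\le C^{|w|}\beta_w,\qquad\|a\sqcup\!\sqcup b\|\le C\|a\|\|b\|,\qquad\|ai\|\le C\|a\|\tag{3}$$
for all words $w$, polynomials $a,b$ and letters $i$.

*Words.* By (1), $[u]_m\le2^{|u|}\beta_u$ for every word $u$. Deleting at most $N$ letters from a nonempty $w$ multiplies $\beta_w$ by at most $|w|^N$. This gives the first bound.

*Products.* Since $Y_s$ and $Y_{s,t}$ are group-like, $T^j(a\sqcup\!\sqcup b)=\sum_lT^l(a)T^{j-l}(b)$. Therefore
$$R^m(a\sqcup\!\sqcup b)=R^m(a)R^0(b)+\sum_{j<m}T^j(a)R^{m-j}(b).$$
Also $T^j=R^j-R^{j+1}$, and $\partial_v(a\sqcup\!\sqcup b)$ is a sum of $2^{|v|}$ terms $\partial_{v'}a\sqcup\!\sqcup\partial_{v''}b$ with $|v'|+|v''|=|v|$. The second bound follows.

*Appending a letter.* For nonempty $v$, the polynomial $\partial_v(ai)$ equals $\partial_ua$ if $v=ui$, and is zero otherwise. So it remains to bound $[ai]_m$ for $m\le N$. For $s<r<t$, the relation $Y_{s,t}=Y_{s,r}Y_{r,t}$ gives
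$$R^{N+1}_{s,t}(ai)=R^{N+1}_{s,r}(ai)+R^{N+1}_{r,t}(ai)+\sum_{|u|<N}R^{N-|u|}_{s,r}(\partial_ua)\langle Y_{r,t},ui\rangle.$$
Taking $r$ to be the midpoint, we get
$$[ai]_{N+1}\le2^{1-(N+1)/p}[ai]_{N+1}+C'\|a\|.$$
Since $N+1>p$, it follows that $[ai]_{N+1}\le C''\|a\|$. For $1\le j\le N$ we have $|T^j_{s,t}(ai)|\le d^{j-1}\|a\|(t-s)^{j/p}$. This bounds $[ai]_m$ for $1\le m\le N$. Finally $[ai]_0\le[ai]_1$, because $\langle Y_0,ai\rangle=0$. This proves (3).

By induction on the construction of $Q$, (3) gives $\|Q\|\le C^{2n-1}\prod\beta_{w_l}$ for $n\ge1$. Take $\kappa=C^2$. ∎

**Proposition 6.** *Every $p$-rough path satisfies $\Lambda_p(X_1)\le V_p(X)$ and $N_p(X_1)\le C_{p,d}V_p(X)$.*

*Proof.* Parametrise $X$ as in (2). Let $P$ have $k$ layers and degree $n$. We show that for every integer $J\ge1$,
$$|\langle X_1,P\rangle|\le\binom{J+k-1}{k}\,n_1\cdots n_k\,\Big(V_p(X)+2\kappa H(k/J)^{1/p}\Big)^n\operatorname{vol}(P)^{1/p}.\tag{4}$$
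The first assertion follows by fixing $k$ and letting $n\to\infty$ and then $J\to\infty$. The second follows by taking $J=k$, since the prefactor is then at most $8^n$.

Expand each layer according to which of its words supplies the last letter. This writes $P$ as a sum of terms $c_1i_1\cdots c_ki_k$, where $c_j$ is $b_j$ with the last letter $i_j$ of one word removed. Give such a term the weight $\prod\beta_w$, the product being over the words in $c_1,\dots,c_k$. Removing a letter from $w$ multiplies $\beta_w$ by at most $|w|$. So the weights sum to at most $n_1\cdots n_k\prod_{j,l}\beta_{w_{jl}}$.

We derive an algebraic identity by first supposing that $X$ is the lift of a piecewise smooth path. Then
$$\langle X_1,c_1i_1\cdots c_ki_k\rangle=\int_{0=t_0<t_1<\dots<t_k<1}\ \prod_{j=1}^k\langle X_{t_{j-1},t_j},c_j\rangle\,dX^{i_j}_{t_j}.$$
Split the domain according to the values $\tau_j=\lfloor Jt_j\rfloor/J$. There are $\binom{J+k-1}k$ pieces. On each piece, factor $\langle X_{t_{j-1},t_j},c_j\rangle$ over the words $w$ of $c_j$, and substitute
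$$\langle X_{t_{j-1},t_j},w\rangle=\sum_{w=uvz}(-1)^{|u|}\langle X_{\tau_{j-1},t_{j-1}},\overleftarrow u\rangle\,\langle X_{\tau_{j-1},\tau_j},v\rangle\,\langle X_{\tau_j,t_j},z\rangle .$$
The middle factors are constant on the piece. The remaining integral factors over the intervals $[h/J,(h+1)/J]$. Each factor has the form $\langle X_{h/J,(h+1)/J},Q\rangle$, where $Q$ is built as in Lemma 5 from words $\overleftarrow u$ and $z$ by shuffling and by appending letters $i_j$.

The result is a polynomial identity in the coefficients of degree at most $n$ of the $J$ increments $X_{h/J,(h+1)/J}$. By Chow's theorem it holds for arbitrary group-like increments, and so for our rough path.

Apply Lemma 5 on each interval, with $\eta=HJ^{-1/p}$, and sum over the splittings $w=uvz$ using (1). One piece contributes at most the weight of the term times $\prod_jr_j^{n_j}$, where
$$r_j=\rho(X_{\tau_{j-1},\tau_j})+2\kappa\eta .$$
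Minkowski's inequality gives $\|r\|_{\ell^p}\le V_p(X)+2\kappa H(k/J)^{1/p}$. The multinomial theorem gives
$$\prod_jr_j^{n_j}\le\Big(\frac{n_1!\cdots n_k!}{n!}\Big)^{1/p}\|r\|_{\ell^p}^n .$$
Summing over pieces and terms proves (4). ∎

## 3. Distributions attached to a group-like series

In §§3–5 we fix $g\in G$ with $\Lambda:=\Lambda_p(g)<\infty$. Single words are layered polynomials with one layer, so $\rho(g)<\infty$. This section uses only that consequence.

### 3.1 A Bernstein-type inequality

For a $d$-tuple $A$ of square complex matrices, put $\|A\|=\max_i\|A_i\|_{\rm op}$ and $A_{i_1\cdots i_n}=A_{i_1}\cdots A_{i_n}$. If $x\in G$ and $\rho(x)<\infty$, the series $x(A)=\sum x_wA_w$ converges absolutely, and $x\mapsto x(A)$ is multiplicative. If the $A_i$ are skew-Hermitian, then $x(A)^*=x^{-1}(A)$, so $x(A)$ is unitary.

**Lemma 7.** *There is $C_g$ such that, for matrices of any size and any $R\ge1$,*
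$$\|g(A+B)\|_{\rm op}\le C_g$$
*whenever $A$ is skew-Hermitian, $\|A\|\le R$ and $\|B\|\le R^{1-p}$.*

*Proof.* Since $t^n/(n!)^{1/p}\le2^{-n}\exp((2t)^p/p)$, every tuple $Z$ satisfies
$$\|g(Z)\|_{\rm op}\le2\exp\big((2d\rho(g)\|Z\|)^p/p\big).$$
Write $B=B'+\sqrt{-1}\,B''$ with $B',B''$ skew-Hermitian and of norm at most $R^{1-p}$. For unit vectors $u,v$ consider the entire function
$$\psi(\zeta)=v^*g(A+B'+\zeta R^pB'')u .$$
For real $\zeta$, unitarity gives $|\psi(\zeta)|\le1$. For $|\zeta|\le2$ the argument of $g$ has norm at most $4R$. So $\log|\psi(\zeta)|\le cR^p$ there, with $c>0$ depending only on $p,d,\rho(g)$.

The harmonic function $\frac2\pi\arg\frac{2+\zeta}{2-\zeta}$ equals $0$ on $(-2,2)$ and $1$ on the upper semicircle of radius $2$. The two-constants theorem therefore gives
$$\log|\psi(\sqrt{-1}\,y)|\le cR^p\cdot\tfrac4\pi\arctan(y/2)\le cR^py\qquad(0<y\le1).$$
Take $y=R^{-p}$. ∎

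### 3.2 A compact group

Let $\mathcal A$ be the countable set of skew-Hermitian $d$-tuples $A$, of all sizes $m_A$, with entries in $\mathbb Q(\sqrt{-1})$. Put
$$K=\prod_{A\in\mathcal A}U(m_A),\qquad\iota(x)=(x(A))_{A\in\mathcal A}.$$
The map $\iota$ is a homomorphism from $\{x\in G:\rho(x)<\infty\}$ to $K$. It is continuous on each $B_L$, by uniform convergence of the series.

A function on $K$, or on a power of $K$, is *smooth* if it is a smooth function of finitely many unitary factors. It is *representative* if it is a polynomial in finitely many matrix entries and their conjugates. On a finite product of unitary groups, the representative functions are exactly the linear combinations of matrix coefficients of finite-dimensional unitary representations. They are dense in $C^\infty$.

Define left-invariant derivations by
$$D_if(y)=\frac{d}{dt}\Big|_{t=0}f\big((y_Ae^{tA_i})_A\big).$$
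For representative $f$ define the series
$$\hat f=\sum_{n\ge0}\ \sum_{i_1,\dots,i_n}(D_{i_1}\cdots D_{i_n}f)(\mathbf1)\ i_1\cdots i_n .$$
It is real if $f$ is real. If $f(y)=v^*\pi(y)u$ for a unitary representation $\pi$, then
$$\hat f_w=v^*A^\pi_wu,\tag{5}$$
where $A^\pi$ is the skew-Hermitian tuple $A_i^\pi=(D_i\pi)(\mathbf 1)$.

Thus $\hat f$ belongs to the space $\mathcal E$ of complex series $a$ with $|a_w|\le C^{1+|w|}$ for some $C$. This space is closed under concatenation and shuffle. For $a\in\mathcal E$ and $r\ge0$ put
$$\|a\|_r=\sum_w|a_w|\beta_wr^{|w|}<\infty .$$
Checking on words shows that
$$\|a\sqcup\!\sqcup b\|_r\le\|a\|_{2r}\|b\|_{2r}.\tag{6}$$

**Lemma 8.** *Let $f,h$ be representative functions on $K$.*

1. *$\widehat{fh}=\hat f\sqcup\!\sqcup\hat h$, and $\hat f=f(\mathbf1)\,\emptyset+\sum_i\widehat{D_if}\,i$.*
2. *If $f(yy')=\sum_\alpha f'_\alpha(y)f''_\alpha(y')$ with representative $f'_\alpha,f''_\alpha$, then for $a,b\in\mathcal E$ and each letter $i$,*
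$$\hat f\sqcup\!\sqcup(a\,i\,b)=\sum_\alpha(\hat f'_\alpha\sqcup\!\sqcup a)\,i\,(\hat f''_\alpha\sqcup\!\sqcup b).$$
3. *If $x\in G$ and $\rho(x)<\infty$, then $\langle x,\hat f\rangle=f(\iota(x))$.*
4. *For $r>0$, the series $\hat f$ with $f$ real are dense in the Banach space of real series with $\|a\|_r<\infty$.*

*Proof.* Part 1 follows from the Leibniz rule and the definition of $\hat f$.

For part 2, left invariance gives $\hat f_{uv}=\sum_\alpha(\hat f'_\alpha)_u(\hat f''_\alpha)_v$. Combine this with the identity
$$w\sqcup\!\sqcup(a\,i\,b)=\sum_{w=uv}(u\sqcup\!\sqcup a)\,i\,(v\sqcup\!\sqcup b).$$

In part 3, both sides are unital algebra homomorphisms in $f$ that commute with conjugation. By (5) they agree on matrix entries.

For part 4, a bounded functional is a series $x$ with $|x_w|\le C\beta_wr^{|w|}$. If it annihilates every $\hat f$, then $x(A)=0$ for all $A\in\mathcal A$. By continuity this holds for all skew-Hermitian tuples, and by analytic continuation for all complex tuples. Given $w=i_1\cdots i_n$, take $Z_i=\sum_{j:\,i_j=i}E_{j-1,j}$, where the $E_{j,l}$ are the matrix units indexed by $0,\dots,n$. Then $x_w=x(Z)_{0,n}=0$. The Hahn–Banach theorem finishes the proof. ∎

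Parts 3 and 4 show that $\iota$ is injective. We identify $x$ with $\iota(x)$ from now on. On each compact ball $B_L$ the topologies of $G$ and $K$ agree.

### 3.3 The distributions

For a word $I=i_1\cdots i_k$, with $k\ge0$, define a linear functional on the representative functions on $K^{k+1}$ by
$$\mu_I(f_0\otimes\cdots\otimes f_k)=\langle g,\ \hat f_0\,i_1\,\hat f_1\cdots i_k\,\hat f_k\rangle .$$
For orientation, if $g$ were the signature of a smooth path, we would have
$$\mu_I(F)=\int_{t_1<\dots<t_k}F(X_{0,t_1},X_{t_1,t_2},\dots,X_{t_k,1})\,dX^{i_1}_{t_1}\cdots dX^{i_k}_{t_k}.$$

**Proposition 9.** *The functional $\mu_I$ extends uniquely to smooth functions so as to be a distribution on each finite subproduct. For smooth $F$ on $K^{k+1}$ and smooth $\phi$ on $K$,*
$$\mu_I\Big(F(x_0,\dots,x_k)\big(\phi(x_k)-\phi(\mathbf1)\big)\Big)=\sum_{i=1}^d\mu_{Ii}\Big(F(x_0,\dots,x_{k-1},x_kx_{k+1})\,(D_i\phi)(x_k)\Big).\tag{7}$$

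*Proof.* Let $f_j=v_j^*\pi_j(\cdot)u_j$ with unit vectors $u_j,v_j$, and let $R=\max(1,\|A^{\pi_0}\|,\dots,\|A^{\pi_k}\|)$. Put $A=\bigoplus_{j=0}^kA^{\pi_j}$. Let $B_i$ have block $(j-1,j)$ equal to $u_{j-1}v_j^*$ whenever $i_j=i$, with all other blocks zero. Then $\|B\|\le1$. By (5), the $(0,k)$ block of $g(A+\varepsilon B)$ satisfies
$$v_0^*\,g(A+\varepsilon B)_{0,k}\,u_k=\varepsilon^k\mu_I(f_0\otimes\cdots\otimes f_k).$$
Lemma 7 with $\varepsilon=R^{1-p}$ gives
$$|\mu_I(f_0\otimes\cdots\otimes f_k)|\le C_gR^{k(p-1)}.\tag{8}$$

Fix a finite subproduct $K'$ of $K$. The irreducible representations of $(K')^{k+1}$ are the products $\pi_0\otimes\cdots\otimes\pi_k$ of irreducible representations of $K'$. Both $\|A^\pi\|$ and $\dim\pi$ grow at most polynomially in the highest weight of $\pi$. The Peter–Weyl coefficients of a smooth function decay faster than any power of the highest weight, with bounds in terms of its $C^m$ norms. So by (8), termwise application of $\mu_I$ defines a distribution on $(K')^{k+1}$. By density these extensions are unique, and consistent as $K'$ varies.

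Both sides of (7) are continuous in $F$ and $\phi$ on each finite subproduct. So we may assume that $\phi$ and $F=f_0\otimes\cdots\otimes f_k$ are representative. Write $f_k(yy')=\sum_\alpha f'_\alpha(y)f''_\alpha(y')$. Parts 1 and 2 of Lemma 8 give
$$\hat f_k\sqcup\!\sqcup\big(\hat\phi-\phi(\mathbf1)\emptyset\big)=\sum_i\hat f_k\sqcup\!\sqcup\big(\widehat{D_i\phi}\,i\big)=\sum_{i,\alpha}\widehat{f'_\alpha D_i\phi}\ \,i\ \hat f''_\alpha .$$
Concatenate with $\hat f_0i_1\cdots\hat f_{k-1}i_k$ on the left and pair with $g$. This is (7). ∎

Define $\operatorname{supp}\mu_I$ as the set of points having no neighbourhood $O$ such that $\mu_I$ vanishes on all smooth functions supported in $O$. If a smooth $F$ has support disjoint from $\operatorname{supp}\mu_I$, then $\mu_I(F)=0$. To see this, cover the compact set $\operatorname{supp}F$ by finitely many basic open sets on which $\mu_I$ vanishes, and use a partition of unity on a finite subproduct.

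Put
$$\Sigma_k=\bigcup_{|I|=k}\operatorname{supp}\mu_I\subset K^{k+1}.$$
These sets are compact. By Lemma 8(3), $\mu_\emptyset$ is evaluation at $g$, so $\Sigma_0=\{g\}$.

## 4. The supports have bounded $p$-variation

We first put the hypothesis on $g$ in multilinear form.

**Lemma 10.** *Fix $k$ and $L>\Lambda$. There are a constant $C$ and a finite set $\Theta\subset\{r\in(0,\infty)^k:\|r\|_{\ell^p}\le L\}$ such that*
$$|\langle g,b_1\cdots b_k\rangle|\le C\sum_{r\in\Theta}\ \prod_{j,l}\|a_{jl}\|_{r_j}$$
*whenever $b_j=a_{j1}\sqcup\!\sqcup\cdots\sqcup\!\sqcup a_{jm_j}$ with $a_{jl}\in\mathcal E$. Neither $C$ nor $\Theta$ depends on the $m_j$.*

*Proof.* All expansions converge absolutely. By multilinearity it suffices to treat words $a_{jl}=w_{jl}$. Empty words and empty layers can be discarded, and the case of total degree zero is trivial.

Choose $\Lambda<L_1<L_2<L$. By the definition of $\Lambda$, every layered $P$ with at most $k$ layers satisfies $|\langle g,P\rangle|\le C_1L_1^{|P|}\operatorname{vol}(P)^{1/p}$. Stirling's formula gives
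$$\frac{n_1!\cdots n_k!}{n!}\le C_2(n+1)^k\prod_j(n_j/n)^{n_j}.$$
Hence
$$|\langle g,P\rangle|\le C\prod_js_j^{n_j}\prod_{j,l}\beta_{w_{jl}},\qquad s_j=L_2(n_j/n)^{1/p}.$$
Here $\|s\|_{\ell^p}=L_2$. Round each $s_j$ up to a positive multiple of a fixed $\delta>0$. For small $\delta$, the rounded vectors form a finite set $\Theta$ with the required properties. ∎

A *grouping* of $(x_0,\dots,x_k)$ is a list $(z_1,\dots,z_l)$ obtained by dividing the entries into consecutive nonempty blocks and multiplying within each block.

**Proposition 11.** *Let $(z_1,\dots,z_l)$ be a grouping of a point of $\Sigma_k$. Then every $z_j$ lies in $B_\Lambda$, and*
$$\sum_j\rho(z_j)^p\le\Lambda^p .$$

*Proof.* Fix a word $I$ of length $k$ and a division into blocks. Regard the $z_j$ as functions on $K^{k+1}$.

*Step 1: an inequality on the support.* Let $f_1,\dots,f_l$ be real representative functions, let $m_1,\dots,m_l\ge0$ be integers, and let $L>\Lambda$. Put
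$$h=\prod_jf_j(z_j)^{m_j},\qquad D=\max_{r\ge0,\ \|r\|_{\ell^p}\le L}\ \prod_j\|\hat f_j\|_{r_j}^{m_j}.$$
We claim that
$$|h|\le D\quad\text{on }\operatorname{supp}\mu_I.\tag{9}$$

Let $F=F_0\otimes\cdots\otimes F_k$ be representative. If the $j$-th block is $\{s,\dots,t\}$, put $a_j=\hat F_s\,i_{s+1}\cdots i_t\,\hat F_t\in\mathcal E$. Let $i'_1,\dots,i'_{l-1}$ be the letters of $I$ that separate the blocks. Repeated use of parts 1 and 2 of Lemma 8 gives
$$\mu_I(Fh^n)=\Big\langle g,\ \big(a_1\sqcup\!\sqcup\hat f_1^{\,\sqcup\!\sqcup\,nm_1}\big)\,i'_1\cdots i'_{l-1}\,\big(a_l\sqcup\!\sqcup\hat f_l^{\,\sqcup\!\sqcup\,nm_l}\big)\Big\rangle .$$
By Lemma 10 with $2l-1$ layers, $|\mu_I(Fh^n)|\le C_FD^n$ for all $n$.

By Proposition 9, $\nu(\chi)=\mu_I(F\cdot\chi\circ h)$ defines a compactly supported distribution on $\mathbb R$. Its moments are bounded by $C_FD^n$, so its Fourier transform has exponential type at most $D$. By the Paley–Wiener–Schwartz theorem, $\nu$ is supported in $[-D,D]$.

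Thus $\mu_I(F\cdot\chi\circ h)=0$ whenever $\chi$ is smooth and vanishes near $[-D,D]$. By linearity and density this holds for all smooth $F$. If $|h(x)|>D$, choose such a $\chi$ equal to $1$ near $h(x)$. Then $\mu_I$ vanishes on all smooth functions supported near $x$. This proves (9).

*Step 2: the entries are group-like series.* Fix a point of $\operatorname{supp}\mu_I$. Taking one exponent equal to $1$ and the others zero in (9) gives $|f(z_j)|\le\|\hat f\|_L$ for all real representative $f$. So $\hat f\mapsto f(z_j)$ is a well-defined bounded functional. It is given by a real series $y_j$ with $|(y_j)_w|\le\beta_wL^{|w|}$.

Taking $f=1$ gives $(y_j)_\emptyset=1$. By Lemma 8(1), $y_j$ is multiplicative on shuffle products of series $\hat f$. By (6) and density in $\|\cdot\|_{2L}$, it is multiplicative on shuffle products of words. Hence $y_j\in B_L$, and Lemma 8(3) gives $z_j=\iota(y_j)$.

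*Step 3: the variation bound.* Inequality (9) now reads
$$\prod_j|\langle z_j,\hat f_j\rangle|^{m_j}\le\max_{r\ge0,\ \|r\|_{\ell^p}\le L}\ \prod_j\|\hat f_j\|_{r_j}^{m_j}.$$
By density in $\|\cdot\|_L$, we may replace each $\hat f_j$ by any nonempty word $w_j$. Put $s_j=(|\langle z_j,w_j\rangle|/\beta_{w_j})^{1/|w_j|}$. Given a rational probability vector $\theta$, choose $m_j|w_j|$ proportional to $\theta_j$. With the convention $0^0=1$, we get
$$\prod_js_j^{\theta_j}\le\max_{r\ge0,\ \|r\|_{\ell^p}\le L}\ \prod_jr_j^{\theta_j}=L\prod_j\theta_j^{\theta_j/p}.$$
If $s\ne0$, let $\theta_j\to s_j^p/\|s\|_{\ell^p}^p$, keeping $\theta_j=0$ where $s_j=0$. This gives $\|s\|_{\ell^p}\le L$. Take the supremum over the words $w_j$, and let $L\downarrow\Lambda$. ∎

## 5. Construction of the path

**Lemma 12 (splitting).** *Let $x=(x_0,\dots,x_k)\in\Sigma_k$ and $0<\varepsilon<\rho_M(x_k)$. There is $y\in B_\Lambda$ with $\rho_M(y)=\varepsilon$ and*
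$$(x_0,\dots,x_{k-1},\,y,\,y^{-1}x_k)\in\Sigma_{k+1}.$$

*Proof.* By Proposition 11, the set
$$E=\{y\in K:(x_0,\dots,x_{k-1},y,y^{-1}x_k)\in\Sigma_{k+1}\}\cup\{\mathbf1,x_k\}$$
is a compact subset of $B_\Lambda$. In particular, $\rho_M$ is continuous on $E$. Suppose that it omits the value $\varepsilon$ there. Then $E$ is the disjoint union of the compact sets
$$E_0=E\cap\{\rho_M<\varepsilon\}\ni\mathbf1,\qquad E_1=E\cap\{\rho_M>\varepsilon\}\ni x_k .$$
They have disjoint images in some finite subproduct of $K$. So there is a smooth $\phi$ equal to $0$ near $E_0$ and to $1$ near $E_1$. The compact set $Z=\bigcup_i\operatorname{supp}D_i\phi$ is disjoint from $E$.

Let $W\subset K^{k+1}$ be the image of $\{x'\in\Sigma_{k+1}:x'_k\in Z\}$ under the map that multiplies the last two entries. Then $W$ is compact, and $x\notin W$ because $Z\cap E=\emptyset$. Choose a neighbourhood $O$ of $x$, disjoint from $W$, on which $\phi$ of the last entry equals $1$.

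Let $F$ be smooth and supported in $O$, and let $|I|=k$. The left side of (7) is $\mu_I(F)$. Each test function on the right has support disjoint from $\Sigma_{k+1}$, so the right side is zero. Hence $x\notin\Sigma_k$, a contradiction.

So $\rho_M(y)=\varepsilon$ for some $y\in E$. This $y$ is neither $\mathbf 1$ nor $x_k$, so it has the required property. ∎

**Proof of Theorem 1.** Proposition 6 shows that (1) implies (2). Since $\Lambda_p\le N_p$, (2) implies (3). Assume (3), and keep the notation above.

Fix $M\ge1$. Start from $(g)\in\Sigma_0$, and apply Lemma 12 with $\varepsilon=1/M$ as long as the last entry has $\rho_M>1/M$. After $k$ steps, Proposition 11 gives $kM^{-p}\le\Lambda^p$, so the process stops. We obtain $(x_0,\dots,x_k)\in\Sigma_k$ with
$$x_0\cdots x_k=g,\qquad\rho_M(x_j)\le1/M\quad\text{for all }j.$$

Put $y_0=\mathbf1$ and $y_j=x_0\cdots x_{j-1}$ for $1\le j\le k+1$. Put $v_0=0$ and
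$$v_j=\max_{0=j_0<\dots<j_l=j}\ \sum_{a=1}^l\rho(y_{j_{a-1}}^{-1}y_{j_a})^p .$$
By this definition and Proposition 11,
$$v_i+\rho(y_i^{-1}y_j)^p\le v_j\le\Lambda^p\qquad(i<j).$$
Define $X^{(M)}_t=y_j$, where $j$ is the largest index with $v_j\le\Lambda^pt$. This step function takes values in $B_\Lambda$, starts at $\mathbf1$ and ends at $g$.

Suppose that times $s<t$ correspond to indices $i<j$. Then $v_{i+1}>\Lambda^ps$ and $v_j\le\Lambda^pt$. Hence
$$\rho_M(X^{(M)}_{s,t})\le\rho_M(x_i)+\rho(y_{i+1}^{-1}y_j)\le\frac1M+\Lambda(t-s)^{1/p}.\tag{10}$$
The final bound is trivial if $i=j$.

By Tychonoff's theorem, the sequence $(X^{(M)})_M$ has a cluster point $X$ in $B_\Lambda^{[0,1]}$. It satisfies $X_0=\mathbf1$ and $X_1=g$. Each $\rho_m$ is continuous, and $\rho_m\le\rho_M$ for $M\ge m$. So (10) gives $\rho_m(X_{s,t})\le\Lambda(t-s)^{1/p}$ for all $m$, that is,
$$\rho(X_{s,t})\le\Lambda(t-s)^{1/p}.$$
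Thus $X$ is continuous and $V_p(X)\le\Lambda$. This proves (1).

By Proposition 6, no $p$-rough path with signature $g$ has smaller $V_p$, and $N_p(g)\le C_{p,d}\Lambda$. ∎

## 6. Proofs of Theorems 2–4

**Proof of Theorem 2.** Necessity is the elementary bound on iterated integrals. Conversely, a layered polynomial $P$ of degree $n$ is a sum of $n!\operatorname{vol}(P)$ words. The hypothesis therefore gives $|\langle g,P\rangle|\le L^n\operatorname{vol}(P)$. So $\Lambda_1(g)\le L$, and Theorem 1 applies. ∎

**Proof of Theorem 3.** Let $e_1,e_2$ be the first two basis vectors. For numbers $\varepsilon_j\in(0,1]$ put
$$g^{(0)}=\mathbf1,\qquad g^{(j)}=g^{(j-1)}\exp(je_1)\exp(\varepsilon_je_2)\exp(-je_1).$$
We choose the $\varepsilon_j$ inductively so that
$$|g^{(j)}_w|<\frac{c_{|w|}^{|w|}}{|w|!}\quad(w\ne\emptyset),\qquad |g^{(j)}_w-g^{(j-1)}_w|\le2^{-j}\quad(|w|\le j).$$
This is possible for the following reason. Whatever $\varepsilon_j$ is, $g^{(j)}$ is the signature of a path of length at most $j(j+2)$. Since $c_n\to\infty$, the first inequality holds automatically outside a finite set of words that does not depend on $\varepsilon_j$. The finitely many remaining conditions hold for small $\varepsilon_j$, because $g^{(j)}\to g^{(j-1)}$ coefficientwise as $\varepsilon_j\to0$.

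The limit $g=\lim g^{(j)}$ is group-like and has the stated decay. Let $P_n$ be the $n$-th shuffle power of the letter $1$, followed by the letter $2$. It has two layers and volume $1/(n+1)$. For a path $\gamma$ of bounded variation starting at $0$, pairing its signature with $P_n$ gives $\int(\gamma^1)^n\,d\gamma^2$. Therefore
$$\langle g,P_n\rangle=\sum_{j\ge1}\varepsilon_jj^n .$$
This grows faster than every exponential in $n$. So $\Lambda_p(g)=\infty$ for every $p$, and Theorem 1 applies. ∎

**Proof of Theorem 4.** Necessity follows from $\langle X_1,a\sqcup\!\sqcup a\rangle=\langle X_1,a\rangle^2$ and Proposition 6. For $p=1$ the coefficient bound is clearly necessary. It also implies the bound on $P\sqcup\!\sqcup P$, which is a sum of $(2|P|)!\operatorname{vol}(P)^2$ words.

For sufficiency, take $C>0$. In this proof all products and powers of polynomials are shuffle products, and $\Phi(a)=\langle\Phi,a\rangle$. For a nonempty word $w$ put $c_w=C^{|w|}\beta_w$. The hypothesis for the one-layer polynomial $w^m$ gives $\Phi(w^{2m})\le c_w^{2m}$. Repeated use of the Cauchy–Schwarz inequality gives, for $j\ge2$,
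$$\Phi(a^2w^2)\le\Phi(a^2)^{1-2^{1-j}}\,\Phi\big(a^2w^{2^j}\big)^{2^{1-j}},\qquad\Phi\big(a^2w^{2^j}\big)\le\Phi(a^4)^{1/2}c_w^{2^j}.$$
Letting $j\to\infty$, we obtain $\Phi(a^2w^2)\le c_w^2\,\Phi(a^2)$.

So the words act by multiplication as commuting bounded self-adjoint operators on the Hilbert space defined by the form $\Phi(ab)$. The spectral theorem gives a probability measure $\nu$ on the real characters of the shuffle algebra, that is, on $G$, with mean $\Phi$.

It remains to show that $\nu$ is carried by signatures. Markov's inequality gives
$$\nu\{x:q_P(x)>3dC\}\le(3d)^{-2|P|}.$$
There are at most $(3d)^n$ layered expressions of degree $n$. Indeed, one chooses $n$ letters, and at each gap one continues the word, starts a new word or starts a new layer. By the Borel–Cantelli lemma, $\Lambda_p(x)\le3dC$ for $\nu$-almost every $x$.

Let $\mathcal K$ be the set of rough paths with $\rho(X_{s,t})\le3dC(t-s)^{1/p}$, with the topology of uniform convergence of each coefficient. By the Arzelà–Ascoli theorem it is compact and metrisable. By Theorem 1, $\nu$ is carried by the image of $\mathcal K$ under the continuous map $X\mapsto X_1$. A continuous surjection between compact metric spaces has a Borel section. So $\nu$ lifts to a probability measure on $\mathcal K$, and this measure has expected signature $\Phi$. ∎
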